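\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\Or}{{\rm O}}
\newcommand{\la}[1]{\langle #1\rangle}

\begin{document}

\title[Classification of maximal reflective lattices]{Classification of maximal reflective lattices of signature $(2,n)$, $n\geq 8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A lattice of signature $(2,n)$ is called reflective if it carries a non-constant modular form that vanishes only on mirrors of its reflections. For $n\geq8$ we determine all rational quadratic spaces which contain a reflective lattice. Up to scaling there are $36$, and each is reached by a quasi-pullback of Borcherds' form $\Phi_{12}$. In the same range we show that exactly $64$ maximal even lattices are reflective, and we find the odd primes that can divide the determinant of a primitive reflective lattice. No restriction is placed on the level, the weight or the orders of zeros.
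\end{abstract}

\maketitle

\section{Introduction}

Reflective modular forms appeared in the work of Borcherds \cite{Bo1}, \cite{Bo2} and Gritsenko--Nikulin \cite{GN1} as denominators of Lorentzian Kac--Moody algebras. They have since been used to construct hyperbolic reflection groups and to determine the birational type of modular varieties; see the survey \cite{Gr}. Gritsenko and Nikulin conjectured that only finitely many lattices carry such forms, up to scaling, and asked for their classification. In this article we solve the classification problem up to commensurability in the range $n\geq8$.

Let $L$ be an integral lattice of signature $(2,n)$. We call $L$ \textit{reflective} if some finite-index subgroup of $\Or^+(L)$ has a non-constant holomorphic modular form, possibly with a character, all of whose zeros lie on mirrors of reflections in $\Or^+(L)$. The commensurability class of $\Or^+(L)$ is determined by the space $L\otimes\Q$ up to similarity, that is, up to isometry and scaling.

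\begin{theorem}\label{main}
Exactly $36$ similarity classes of rational quadratic spaces of signature $(2,n)$ with $n\geq8$ contain a reflective lattice. Each of them contains a lattice on which a quasi-pullback of $\Phi_{12}$ is reflective.
\end{theorem}

An even lattice is \textit{maximal} if it has no proper even overlattice. For a positive-definite even lattice $K$, let $M(K)$ be a maximal even overlattice of $2U\oplus K(-1)$; it is unique up to isometry. We put $D_0=0$, $D_1=\la4$, $D_2=2A_1$, $D_3=A_3$.

\begin{theorem}\label{maximal}
Exactly $64$ maximal even lattices of signature $(2,n)$ with $n\geq8$ are reflective. They are the $55$ lattices $M(D_k\oplus Z)$, where $k=n-2-{\rm rk}\,Z$ and
\[
\begin{array}{l|l}
Z & n\\ \hline
0 & \mathbf{8},\mathbf{9},\dots,\mathbf{20},\ \mathbf{22},\ \mathbf{26}\\
A_1 & \mathbf{8},9,\mathbf{10},11,\mathbf{12},13,15,19\\
A_2 & \mathbf{8},9,\mathbf{10},\mathbf{11},\mathbf{12},13,\mathbf{14},\mathbf{16},\mathbf{20}\\
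A_1\oplus A_2 & \mathbf{8},\mathbf{9},\mathbf{10},11,\mathbf{13}\\
2A_2 & 8,9,\mathbf{10},11,12,\mathbf{14}\\
A_1\oplus 2A_2 & \mathbf{8},9,11\\
A_5 & 8,9,10,11\\
E_6 & 8,9,10,11,12
\end{array}
\]
and the nine lattices $M(K)$ with
\[
\begin{array}{l|l}
n & K\\ \hline
8 & \boldsymbol{A_6},\ \ \boldsymbol{A_4\oplus2A_1},\ \ \boldsymbol{A_4\oplus A_2},\ \ A_5\oplus\la{10},\ \ D_4\oplus A_2(5)\\
9 & A_4\oplus A_3,\ \ D_6\oplus\la{10}\\
10 & \boldsymbol{E_7\oplus\la{10}}\\
11 & A_9
\end{array}
\]
The entries in boldface represent the classes of Theorem \ref{main}.
\end{theorem}

The list also constrains the non-maximal lattices. Call $L$ \textit{primitive} if the values of its bilinear form generate $\Z$.

\begin{theorem}\label{primes}
Let $n\geq8$. An odd prime $p$ divides the determinant of some primitive reflective lattice of signature $(2,n)$ exactly in the following cases: $p=7$ and $n=8$; $p=5$ and $n\leq11$; $p=3$ and $n\in\{8,\dots,14,16,20\}$.
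\end{theorem}

Earlier results are of two kinds. The first concerns finiteness. Ma proved it for $2$-reflective lattices with $n\geq7$ \cite{Ma1}, and for reflective forms of bounded slope with $n\geq4$ \cite{Ma2}. Wang \cite{W3} proved it for lattices containing $2U$, and showed that reflective lattices exist only for $n\leq20$ and $n=22,26$. Li and Wang \cite{LW} recently proved finiteness for forms with zeros of bounded order. These results do not produce a list.

The second kind gives lists under additional hypotheses: for the paramodular lattices \cite{GN2}, for singular weight \cite{Sch}, \cite{DSW}, for prime level \cite{W1}, for $2$-reflective lattices with $n\geq8$ \cite{W2}, and at the top dimensions $n\geq20$ \cite{W3}. Many of our $64$ lattices were already known to be reflective (see \cite{Gr}, \cite{GN3}, \cite{W1}), and the main new point is that the lists are complete. We do not enumerate the non-maximal reflective lattices inside the $36$ spaces, and we do not treat $n\leq7$.

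In \S\ref{sec:red} we pass from an arbitrary reflective lattice to a vector-valued modular form on a maximal lattice $M(K)$. Such a form forces the components of the root system of every lattice in the genus of $K$ to share a weighted Coxeter number (\S\ref{sec:roots}). This identity is due to Borcherds \cite{Bo2} and Gritsenko \cite{Gr}, and its use for classification is due to Wang \cite{W1}, \cite{W3}. It parallels the method of Vinberg and Esselmann \cite{Es} for hyperbolic reflection groups. The difficulty is to exclude infinitely many genera. We do this in \S\ref{sec:large} by finding a member of the genus with a short dual vector that leaves no room for roots of large norm. The remaining genera are excluded in \S\ref{sec:small}, and the forms are constructed in \S\ref{sec:constr}. No computer calculation is used.

\section{Basic reductions}\label{sec:red}

From now on we reverse the sign of the bilinear form, so that the signature is $(n,2)$ and $M(K)\supset2U\oplus K$. We put $Q(x)=(x,x)/2$ and $r=n-2\geq6$. For an even lattice $M$ we write $M_p=M\otimes\Z_p$, and $G_M=M^\vee/M$ for the discriminant form, with values in $\Q/\Z$. The $p$-part of a discriminant form $G$ is $G_p$. The lattice $M$ is maximal if and only if $G_M$ is anisotropic. The \textit{anisotropic plane} at $p$ is the anisotropic form on $(\Z/p)^2$ with values in $p^{-1}\Z/\Z$. It has signature $4$.

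An \textit{input} for $M$ is a nearly holomorphic modular form $f=\sum f_\gamma\e_\gamma$ of weight $-r/2$ for the dual Weil representation $\rho$ of $G_M$. Let $c(\gamma,e)$ be the coefficient of $q^{-e}$ in $f_\gamma$. If the principal part is integral, the Borcherds lift of $f$ has weight $c(0,0)/2$. Its order along $x^\perp$, for primitive $x\in M^\vee$, is $\sum_{t\geq1}c(tx,t^2Q(x))$ (\cite{Bo2} Theorem 13.3). Conversely, if $M$ splits off $U\oplus U(N)$ for some $N$, then every modular form for the discriminant kernel whose divisor is a linear combination of Heegner divisors is such a lift (\cite{Br} Theorem 1.2).

Our inputs will satisfy
\begin{equation}\label{refl}
c(\gamma,e)\neq0,\ e>0\quad\Longrightarrow\quad e=1/m\ \text{ and }\ m\gamma=0\ \text{ for some }m\in\mathbb N.
\end{equation}
For squarefree level, part (2) of the next lemma is due to Dittmann \cite{Di}.

\begin{lemma}\label{valence}
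Let $f$ be an input satisfying \eqref{refl} with $f_0\neq0$, and let $G=G_M$.
\begin{enumerate}
\item We have $r\leq24$, and $r\leq11$ if $c(0,1)=0$. Some $c(\gamma,1/d)$ with $d\leq3$ is nonzero.
\item If $p$ is odd and $G_p$ has a nonzero isotropic element, then $r(p+1)\leq48$.
\item The set $\Sigma$ of primes $p\geq5$ for which $G_p$ is the anisotropic plane is $\emptyset$, $\{5\}$ or $\{7\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\la{f,\lambda}\neq0$ for some $\lambda\in\mathbb C[G]$. Multiply the translates $\la{f,\rho(g)\lambda}$, where $g$ runs over ${\rm Mp}_2(\Z)$ modulo a small normal congruence subgroup. The valence formula for the product shows that the mean pole order of the translates at $\infty$ is at least $r/24$. Taking $\lambda=\e_0$ gives (1), since $f_0$ itself has no pole when $c(0,1)=0$.

Write $\rho=\otimes\rho_p$, and let $p$ be odd. If the lower left entry of $g$ is prime to $p$, then the coefficient of $\e_0$ in $\rho_p(g)\e_\delta$ depends only on $g$ and $Q(\delta)$. For the anisotropic plane and $\delta=0$ it is $-1/p$. The remaining $g$ form a proportion $1/(p+1)$. By \eqref{refl}, $f_\gamma$ has pole order at most $1/m$, where $m$ is the order of $\gamma$.

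(2) If all polar terms have $\gamma_p\neq0$, then $r\leq24/p$. Otherwise take a polar term with $\gamma_p=0$ and an isotropic $h$ of order $p$, and put $\lambda=\sum_{k\bmod p}(\e_\gamma-\e_{\gamma+kh})$. The exponent of this term has denominator prime to $p$, so by \eqref{refl} it survives in $\la{f,\lambda}$. Outside a proportion $1/(p+1)$ of the $g$, the vector $\rho(g)\lambda$ involves only classes with nonzero $p$-part. So the mean pole order is at most $2/(p+1)$.

(3) For $p\in\Sigma$ the representation $\rho_p$ has no invariant vector, so $\e_0$ is a linear combination of vectors $\e_0-\rho_p(g_p)\e_0$. Hence $\la{f,\lambda}\neq0$ for a tensor product $\lambda$ of such vectors at $p\in\Sigma$ and of $\e_0$ at the other primes. The $p$-factor of $\rho(g)\lambda$ involves $\e_0$ for a proportion at most $2/(p+1)$ of the $g$, independently for different $p$. Thus
\[
\frac14\leq\frac r{24}\leq\prod_{p\in\Sigma}\Bigl(\frac2{p+1}+\frac{p-1}{p+1}\cdot\frac1p\Bigr).
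\]
The factor is $7/15$ for $p=5$, is $5/14$ for $p=7$, and is at most $8/33$ for $p\geq11$.
\end{proof}

An input for a maximal lattice is called \textit{admissible} if its principal part is
\[
\sum_{m\geq1}c_m\,q^{-1/m}\sum_{Q(\gamma)=1/m}\e_\gamma ,
\]
where $c_d\geq0$ for squarefree $d$, one of $c_1,c_2,c_3$ is positive, and $c_4\geq0$ if $c_1=0$. We put $c_m=0$ when $1/m\notin Q(G)$. We do not require the lift to be holomorphic, because Step 3 below need not preserve holomorphy.

\begin{proposition}\label{reduction}
Let $L$ be reflective. Then some maximal even lattice $L'$ in a space similar to $L\otimes\Q$ has an admissible input. If $L$ is maximal even, we can take $L'=L$. If $L$ is primitive and $p$ is an odd prime dividing $\det L$, then either $r(p+1)\leq48$ or we can take $\det L'$ divisible by $p$.
\end{proposition}

\begin{proof}
\textit{Step 1.} Scale $L$ to be even, and let $M$ be maximal among its $\Or(L)$-invariant even overlattices. Consider the $\mathbb F_p$-space $E=\{\gamma\in G_M: p\gamma=0,\ pQ(\gamma)=0\}$. The isotropic elements of its radical form an invariant subgroup, which must be zero. So every isotropic element of order $p$ lies in a hyperbolic plane in $E$, and this plane lifts to a summand $U(p)$ of $M_p$. Repeating this, we get
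\[
M_p=aU\oplus bU(p)\oplus M_p^{\rm an},\qquad a+b\geq3,
\]
with $M^{\rm an}_p$ maximal and anisotropic. Let $M^\sharp$ be the lattice $\{x\in M^\vee\cap p^{-1}M: pQ(x)\in\Z\}$ with the form $pQ$. It has the same shape, with $a$ and $b$ exchanged at $p$, and the same orthogonal group. We may therefore assume that $a\geq b$ at every prime. Then $M$ contains $2U$ locally, and hence globally, because it is unique in its genus.

\textit{Step 2.} Taking a power and a product of translates as in \cite{Ma1} \S2, we obtain a reflective form $F$ for $\Or^+(M)$ with trivial character. By the Eichler criterion and \cite{Br}, we may assume that $F$ is the lift of an input $f$. The weight of $F$ is positive, so $f_0\neq0$.

As $M$ contains $U$, every pair $(\gamma,e)$ with $e\equiv Q(\gamma)$ is represented by a primitive vector of $M^\vee$. Suppose that $c(\gamma,e)\neq0$ with $e>0$. Take $t$ maximal with $c(t\gamma,t^2e)\neq0$, and let $x$ be primitive and represent $(t\gamma,t^2e)$. Then $x^\perp$ is a mirror, so $x/Q(x)\in M$. This gives \eqref{refl} (cf.\ \cite{W3} Lemma 2.1). It follows that $c(\gamma,1/d)$ is an order of $F$ for squarefree $d$, and that so is $c(\gamma,1/4)$ if $c(0,1)=0$. These numbers are thus nonnegative.

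\textit{Step 3.} By Lemma \ref{valence} we have $c(\gamma,1/d)>0$ for some $d\leq3$. We arrange that $\gamma$ has no component in the discriminant forms of the summands $bU(p)$.

This can fail only if $d=p$ and $b\geq1$. In that case a primitive $x\in M^\vee$ representing $(\gamma,1/p)$ is a vector of $M^\sharp$ of norm $2$, primitive in $(M^\sharp)^\vee$. We claim that Step 2 applies to $M^\sharp$, which splits off $U\oplus U(p)$. Two primitive vectors of $(M^\sharp)^\vee$ with the same norm and class are equivalent under each $\Or(M^\sharp_\ell)=\Or(M_\ell)$. Indeed, Eichler transvections and $\Or(U_\ell)$ bring both to the form $u_1+\beta u_2+x_0$, where $u_1,u_2$ is the basis of $U$ and $x_0\perp U$ is a fixed representative of the class. The two vectors are then equivalent under $\Or^+(M)$, by the Eichler criterion for $M$ and the surjectivity of $\Or^+(M)\to\Or(G_M)$ \cite{Ni}. So the divisor of $F$ is a combination of Heegner divisors of $M^\sharp$, as claimed. We replace $M$ by $M^\sharp$, for which $c(0,1)>0$.

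Now let $H$ be a maximal isotropic subgroup of the sum of the discriminant forms of the $bU(p)$. It defines a maximal overlattice $L'$ with $G_{L'}=H^\perp/H$, and $\gamma\in H^\perp$. Summing the components of $f$ over the cosets of $H$ in $H^\perp$ gives an input for $L'$ (cf.\ \cite{W3} Lemma 3.3). We average it over $\Or(G_{L'})$. This group is transitive on the elements with a given value of $Q$, by Witt's theorem at odd primes and by inspection of the forms listed in \S\ref{ssec:genera} at $2$. The result is admissible.

\textit{Step 4.} For the last assertion we first modify $L$ at $p$. If the highest Jordan component of $L_p$ has scale $p^k$ with $k\geq2$, then adding $p^{k-1}L_p^\vee$ lowers that scale to $p^{k-2}$. We repeat this as long as the result is not unimodular. After passing to the scaled dual at $p$ if necessary, we reach $X_0\oplus X_1(p^k)$ with $X_i$ unimodular, $X_1\neq0$, $k\in\{1,2\}$ and ${\rm rk}\,X_0\geq5$. This lattice is invariant and contains $2U$. Now apply Step 1 at the other primes, and Step 2. If $G_p$ has a nonzero isotropic element, use Lemma \ref{valence} (2). Otherwise Step 3 does not change $|G_p|$.
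\end{proof}

\section{Root systems in a genus}\label{sec:roots}

\subsection{Maximal genera}\label{ssec:genera}

We recall some standard facts (\cite{OM}, \cite{Ni}). The maximal even lattices in a positive-definite rational space $V$ form a single genus $\g$, and every even lattice in $V$ lies in one of them. Their discriminant form $G$ is the anisotropic representative of a Witt class which depends additively on $V$. The genus is determined by $G$ and the rank, and the rank is congruent to the signature of $G$ modulo $8$. We write $X^+$ for a maximal even overlattice of $X$, and $\sim$ for equality of genera.

There are two anisotropic forms on $2$-groups with a given signature $k$, those of $D_k^+$ and $(D_{k-1}\oplus A_1)^+$. The order is a square for the first and twice a square for the second. There are four anisotropic forms on $3$-groups, those of $0,A_2,2A_2,E_6$. Their sets of nonzero values are $\emptyset$, $\{1/3\}$, $\{1/3,2/3\}$, $\{2/3\}$. So each relation $\sim$ below is checked by comparing the ranks, the odd parts of $G$, and the determinants modulo squares.

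A \textit{root} of $K\in\g$ of \textit{type} $m\in\mathbb N$ is a primitive $\alpha\in K^\vee$ with $Q(\alpha)=1/m$.

We will use the following principle, a consequence of the theorems of Hasse--Minkowski and Witt. Prescribe the Gram matrix of some vectors, and require each to lie in the lattice, or in its dual, or to be primitive in the dual. If the Gram matrix is positive-definite and the system is realized in $K_\ell$ for all primes $\ell$, then it is realized in some member of $\g$.

Locally, a maximal lattice of rank $s$ contains every even lattice of rank at most $s-3$. If $s\geq4$, it either splits off $U$ or is the maximal order of the quaternion division algebra. In both cases:
\begin{equation}\label{local}
\parbox{0.82\textwidth}{if $s\geq4$, then $K_\ell^\vee$ primitively represents every number of valuation $\leq0$ whose class lies in $Q(G_\ell)$.}
\end{equation}

\begin{lemma}\label{realize}
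Let $\g$ have rank $s$.
\begin{enumerate}
\item Every positive-definite even lattice of rank at most $s-3$ lies in a member. So does $A_2$ when $s=4$, unless $Q(G_3)=\{0,2/3\}$ or $G_\ell$ is the anisotropic plane for some $\ell\neq3$.
\item If $X$ lies in a member and $G_X$ is an orthogonal summand of $G$, then there is a maximal genus $\g-X$ such that $X\oplus K'\in\g$ for all $K'\in\g-X$.
\item If $s\geq4$ and $1/m\in Q(G)$, then some member has a root of type $m$. If $s\geq6$, we can take this root orthogonal to a sublattice $A_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $s=4$ and $V\otimes\Q_\ell$ does not represent $A_2$, then its sum with $A_2(-1)$ has Witt index $1$. So the Witt class of $G_\ell$ is that of $A_2$ plus the anisotropic plane. (2) Take the maximal lattices in $X^\perp\subset V$. (3) Use \eqref{local}. For the second assertion, first split off $A_2$ if $\ell\neq3$, and first split off the root if $\ell=3$.
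\end{proof}

\subsection{Weighted Coxeter numbers}

Since $G$ is anisotropic, a root $\alpha$ has type $d$ or $4d$ with $d$ squarefree, and $v=d\alpha$, respectively $v=2d\alpha$, lies in $K$. We have $Q(v)=d$ and $v/d\in K^\vee$. So the vectors $v$, which we also call roots, form a crystallographic root system. A root is \textit{isolated} if its component is $A_1$.

A root of type $4d$ spans an orthogonal summand of $K$, and its component contains only the types $4d$ and $2d$. Suppose that a root $\alpha_1+\alpha_2$ of $X_1\oplus X_2$ has type $m$ and that both $\alpha_i$ are nonzero. Then the integers $(\alpha_i,m\alpha_i)$ equal $1$. Hence the root system of a sum is the union of those of the summands, unless both summands have roots of a common type $4d$.

Until the end of \S\ref{sec:small}, $\g$ is a maximal genus of rank $r\geq6$ such that $2U\oplus K$, $K\in\g$, has an admissible input $f$. Every maximal lattice of signature $(n,2)$ has the form $2U\oplus K$. For squarefree $d$ we put
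\[
\mu_d=c_d/d,\qquad \mu_{4d}=(c_{4d}+4c_d)/4d .
\]
The \textit{weight} of a root of type $m$ is $\mu_m$. The \textit{weighted Coxeter number} of a component is the sum of the weights of its roots divided by its rank. Let $d_0\in\{1,2,3\}$ be minimal with $\mu_{d_0}>0$. By Lemma \ref{valence} we have $r\leq24$, and $\mu_1>0$ if $r\geq12$. That lemma applies because the transform of $f_0$ under $\tau\mapsto-1/\tau$ is proportional to $\sum f_\gamma\neq0$.

\begin{lemma}\label{coxeter}
Let $K\in\g$. All components of its root system have the same weighted Coxeter number $C(K)$, and $C(K)=0$ unless the roots span $K\otimes\Q$. If $K$ has a root of type $d_0$, then $C(K)>0$. If $K$ contains an irreducible root lattice of rank $\geq2$ with Coxeter number $h$, then $C(K)\geq h\mu_1$.
\end{lemma}

\begin{proof}
Pair $f$ with the theta series of $K$ attached to a harmonic quadratic polynomial. The result is a nearly holomorphic form of weight $2$ for ${\rm SL}_2(\Z)$, so its constant term is zero. As the polynomial varies, this says that $\sum_\alpha\mu(\alpha)\,{\rm pr}_\alpha$ is a scalar $C(K)$. Here $\alpha$ runs over the roots, $\mu(\alpha)$ is the weight, and ${\rm pr}_\alpha$ is the orthogonal projection to $\Q\alpha$. Taking traces on components gives the first assertion. The others hold because a component containing a root of type $1$ or $d_0$ has no negative weight.
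\end{proof}

We will need the lattices
\begin{gather*}
P_6=(A_5\oplus\la{10})^+,\quad P_7=(D_6\oplus\la{10})^+,\quad P_8=(E_7\oplus\la{10})^+,\\
T=(3A_1\oplus\la{10})^+,\quad S=(A_2\oplus A_2(5))^+,
\end{gather*}
of determinants $15,10,5,20,25$. A simply laced component of type $m$ with Coxeter number $h$ has weighted Coxeter number $h\mu_m$. The following table lists the weighted Coxeter numbers of the components of the other lattices that occur most often.
\[
\begin{array}{l|l}
\la{2d} & 2\mu_{4d}\\
kA_1\ (k\leq3) & 2\mu_4+2(k-1)\mu_2\\
A_2 & 3\mu_1+3\mu_3\\
A_2(2) & 3\mu_2+3\mu_6\\
D_4 & 6\mu_1+6\mu_2\\
D_k\ (k=3\text{ or }k\geq5,\ 8\nmid k) & (2k-2)\mu_1+2\mu_2\\
(D_k\oplus\la{12})^+\ (k=2,4,6) & (2k-2)\mu_1+2\mu_2,\quad 2\mu_6\\
(D_k\oplus\la{20})^+\ (k=4,5,6) & (2k-2)\mu_1+2\mu_2,\quad 2\mu_{10}\\
P_6,\ P_7,\ P_8 & 6\mu_1,\ 10\mu_1,\ 18\mu_1\text{ respectively},\quad 2\mu_5\\
T & 2\mu_1+4\mu_2,\quad 2\mu_5\\
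S & 3\mu_1,\quad 3\mu_5
\end{array}
\]

For $p\geq5$, a \textit{$p$-root} is a root whose type is divisible by $p$. The $p$-roots are orthogonal to all other roots.

\begin{lemma}\label{proots}
Let $p\geq5$, $|G_p|=p^l$ and $K\in\g$. The $p$-roots span a $p$-modular summand of $K_p$, so their rank is at most $l$. If it is less than $l$ and $C(K)>0$, then $K$ has a component $A_{kp-1}$ of type $1$. If moreover $l=1$ and $A_{p-1}$ is the only such component, then it is an orthogonal summand of $K$.
\end{lemma}

\begin{proof}
A component $A_k$ with $k\geq4$ has type $1$. Indeed, suppose that a prime $\ell$ divides its type. Then the vectors $v/\ell$ generate a subgroup of $G_\ell$ of length at least the rank modulo $\ell$ of the Cartan matrix of $A_4$. That rank is $4$, or $3$ for $\ell=5$. But $G_2$ has length at most $3$, and $G_\ell$ has length at most $2$ for odd $\ell$.

Apart from $A_{kp-1}$, the lattice spanned by a component is a scaling of a lattice of determinant prime to $p$. This gives the first assertion, since $v\in pK^\vee$ for $p$-roots $v$. Now let $C(K)>0$. If no $A_{kp-1}$ occurs, the roots span $K_p$, so the $p$-roots have rank $l$. In the last case the determinant of the lattice spanned by the roots has valuation $1$ at $p$. So $A_{p-1}$ splits off at $p$, and it is unimodular at the other primes.
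\end{proof}

\section{Primes larger than three}\label{sec:large}

In this section we prove the following.

\begin{proposition}\label{large}
If a prime $p\geq5$ divides $|G|$, then $2U\oplus K$ is one of the nine lattices in the second table of Theorem \ref{maximal}.
\end{proposition}

We use Lemmas \ref{realize} and \ref{coxeter} freely. For squarefree $D\equiv3\bmod4$ with $D\geq7$, let $J_D$ be generated by $u$, $v$ and $(u+v)/2$, where $u\perp v$, $Q(u)=1$ and $Q(v)=D$. Its discriminant form is generated by $v/D$. Its roots $\pm u,\pm v$ are isolated. So a member with a summand $J_D$ has $C=2\mu_1$.

\begin{lemma}\label{two}
If $|G_p|=p$ for some $p\geq5$, then no member satisfies $C(K)=2\mu_1>0$.
\end{lemma}

\begin{proof}
Such a member has no component $A_{kp-1}$. So it has an isolated $p$-root, whose type $m$ satisfies $\mu_m=\mu_1$. Another member contains $A_2$ and a root of type $m$, again isolated. It gives $2\mu_m\geq3\mu_1$, a contradiction.
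\end{proof}

\subsection{Marked lattices}

Assume that $|G_p|=p\geq5$, and that $2/5\in Q(G)$ if $p=5$. Both quadratic residues and nonresidues occur in the interval $[2,p/2)$ when $p\geq7$. Hence there is $j$ with $2\leq j<p/2$ and $j/p\in Q(G)$. We call $K\in\g$ \textit{marked} if $K^\vee$ contains a vector $y$ with $Q(y)=j/p$ which is not proportional to a root.

There are marked members which contain a given even lattice $X$ of rank at most $r-5$, or a root of type $d_0$. To see this, write $K_\ell=U\oplus K'$ for $\ell\neq p$. Take $y$ primitive in $U$, and place $X$ or the root in $K'$. At $p$ the vector $py$ splits off, with a unimodular complement of rank $r-1$. For $\ell\mid j$ the vector $y$ is primitive in $K_\ell^\vee$ and $Q(y)\in\ell\Z_\ell$, so $y$ is not proportional to a root.

\begin{lemma}\label{marked}
A marked member with $C(K)>0$ has no $p$-root, and hence has a component $A_{kp-1}$ of type $1$. In particular $\mu_1>0$.
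\end{lemma}

\begin{proof}
Let $v\in K$ be a $p$-root with $Q(v)=pe$. Since $py\in K$, we have $(y,v)=ea$ with $a\in\Z$. The vector $x=2y-(a/p)v$ lies in $K^\vee$, and $px\in K$. It is orthogonal to the generator $v/p$ of $G_p$, so $x\in K$. It is nonzero by the choice of $y$. We have
\[
4j=a^2e+p\,Q(x).
\]
As $4j<2p$, this forces $Q(x)=1$, $a$ odd and $pe\equiv3\bmod4$. From $py=(av+px)/2$ we get $(v+x)/2\in K$. Thus $K\supset J_{pe}$. This is a summand, because $J_{pe}^\vee\subset K^\vee$, and we contradict Lemma \ref{two}. For the last assertion take a marked member with a root of type $d_0$.
\end{proof}

\subsection{The primes $p\geq7$}

Suppose first that $|G_p|=p$ for some $p\geq7$. If $r\geq9$, a marked member containing $D_{r-5}$ has no room for a component $A_{kp-1}$. Hence $r\leq8$ and $p=7$. Every marked member with a root of type $1$ then has a summand $A_6$, and $j=3$. We show that $r=6$, so that $A_6\in\g$.

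Let $r=8$. If $|G_3|=9$, mark a member $K'$ of $\g-A_2$. Then $A_2\oplus K'$ would be $A_2\oplus A_6$, which has the wrong determinant. If $|G_3|\leq3$, there is a marked member containing $D_4$, which leaves no room for $A_6$. Indeed, at $3$ the complement of $U$ has a unimodular part of rank at least $5$. At the other primes it suffices that $y$ and $D_4$ span a space of dimension $r-3$.

Let $r=7$. Then every marked member with a root of type $1$ is $A_6\oplus\la{2e}$, whose roots have the types $1$ and $4e$. For $\ell\neq7$ we have $K_\ell=U\oplus X\oplus(U\oplus\la{2e})$ with $X$ unimodular of rank $2$. Place $y$, a root of type $1$ and a root of type $e$ in these three summands. The resulting marked member shows that $e=1$. But then $Q(G)$ contains no $1/m$ with $7\mid m$, and a member containing $D_4$ contradicts Lemma \ref{proots}.

By Lemma \ref{valence} (3), it remains to exclude the case where $G_7$ is the anisotropic plane. Here $J_7$ splits off. Choosing $K'\in\g-J_7$ with a root of type $d_0$, we get $C(J_7\oplus K')=2\mu_1>0$. By Lemmas \ref{two} and \ref{valence} (3), no other prime $\geq5$ divides $|G|$. No member of $\g-J_7$ contains $A_2$. So $r=6$, and $G_3\simeq G_{E_6}$ or $G_2\simeq G_{D_4}$. Since $G_2\oplus G_3$ has signature $2$, the genus contains $2J_7\oplus A_1\oplus\la{12}$ or $2J_7\oplus A_2(2)$.

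In the first case $\mu_{24}=\mu_1$, whereas a member $\la{12}\oplus K'$ with $K'\supset A_2$ gives $2\mu_{24}\geq3\mu_1$.

In the second case the types prime to $7$ are $1,2,6$, and $3\mu_2+3\mu_6=2\mu_1$. A member containing $A_3$ has $C\geq4\mu_1$, so it has no isolated root of these types. Its $7$-roots span a plane which is anisotropic over $\Q_7$. The other roots thus form one component of rank $4$. This component contains $D_4$, because $5\nmid|G|$ rules out $A_4$. So the plane has determinant $3$ modulo squares. It is therefore isotropic over $\Q_7$, a contradiction.

\subsection{The prime $5$}

We may now assume that $5$ is the largest prime dividing $|G|$. Let $J'$ be the lattice with Gram matrix $\left(\begin{smallmatrix}4&1\\1&4\end{smallmatrix}\right)$. Its roots are isolated, of types $3$ and $5$. If $1/3,1/5\in Q(G)$, then $J'$ splits off and
\begin{equation}\label{threefive}
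C(J'\oplus K')=2\mu_3=2\mu_5>0\qquad\text{for all }K'\in\g-J'.
\end{equation}
For the positivity when $d_0\neq3$, choose $K'$ with a root of type $d_0$.

\smallskip
\textit{Case 1: $|G_5|=5$ and $2/5\in Q(G)$.} By Lemma \ref{marked} we have $\mu_1>0$. By Lemma \ref{two}, $J_{15}$ does not split off, so $2/3\notin Q(G)$. The lattice $A_4$ splits off; for $r=6$ this follows from Lemmas \ref{marked} and \ref{proots}. Since $C(A_4\oplus K')=5\mu_1$, no $K'\in\g-A_4$ contains $D_4$. Hence $\g-A_4$ contains $D_1\oplus\la6$, or $D_k\oplus Z$ with $k\leq3$ and $Z\in\{0,A_1,A_2,A_1\oplus A_2\}$.

For $1\leq k\leq3$ we have $A_4\oplus D_k\sim(D_{k+3}\oplus\la{20})^+$. Suppose that the remaining summand $Z$ or $\la6$ is nonzero. This replacement raises $C$ to at least $6\mu_1$, but does not increase the weighted Coxeter number of the component containing that summand. This is a contradiction.

There remain $D_2$, $D_3$, $A_2$ and $A_1\oplus A_2$. The first three give listed lattices. For the last, $Q(G)$ contains no $1/m$ with $5\mid m$, and a member containing $D_4$ contradicts Lemma \ref{proots}.

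\smallskip
\textit{Case 2: $|G_5|=5$ and $1/5\in Q(G)$.} Roots of type $5$ are isolated. If $1/3\in Q(G)$, then a member $A_2\oplus K'$ with such a root gives $2\mu_5=3\mu_1+3\mu_3$, against \eqref{threefive}. So $1/3\notin Q(G)$. If $r\geq12$, then $P_8\oplus K'$ gives $\mu_5=9\mu_1>0$, while $E_8\oplus K'$ with a root of type $5$ gives $\mu_5=15\mu_1$. So $r\leq11$.

We claim that $T$ splits off if $1/2\in Q(G)$. There is a member $K$ containing orthogonal vectors $u,w,v$ with $Q=1,2,5$ such that
\[
g=(u+w+v)/2\in K,\qquad w/2\in K^\vee,\qquad v/5\in K^\vee .
\]
Only the prime $2$ needs comment. There $u$ and $g$ span $U$. Its complement in $\la{u,g,w}$ is generated by $w'=w+(2u-4g)/7$, and we realize $w'/2$ in the dual of $U^\perp$ by \eqref{local}.

The roots $u,w,v$ have the types $1,2,5$, so $C(K)>0$. By Lemma \ref{two} there is a root $x\neq\pm u$ in $K$ with $(x,u)>0$. Pairing with $g$ shows that every vector of $K$ orthogonal to $v$ has even product with $u$. Hence $Q(x)=2$ and $x=u+u'$, where $u'\perp u$ and $Q(u')=1$.

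If $x\perp w$, then $(x+w)/2$ is isotropic in $G$ and so lies in $K$. But it is orthogonal to $v$ and has odd product with $u$. So after changing the sign of $w$ we have $(u',w)=2$. Then $w=u'+u''$ with $u''\perp u,u'$ and $Q(u'')=1$. The vectors $u,u',u'',g$ span $T$. It is a summand, because $T^\vee$ is generated over $T$ by $x/2,w/2,v/5\in K^\vee$. This proves the claim.

An anisotropic form on a $2$-group which does not take the value $1/2$ has order at most $2$. So $\g$ contains one of
\begin{gather*}
P_6,\quad P_7,\quad P_8,\quad A_9,\quad P_6\oplus A_1,\\
T\oplus A_5,\quad T\oplus E_6,\quad T\oplus E_6\oplus A_1,\quad T\oplus E_7.
\end{gather*}
The first four are listed. The last three have $C>0$. They are excluded by $T\oplus E_6\sim P_6\oplus D_4$ and $T\oplus E_7\sim P_7\oplus D_4$, which give different values of $\mu_5/\mu_1$.

The genera of $P_6\oplus A_1$ and $T\oplus A_5$ contain $W$ and $W\oplus2A_1$ respectively, where $W=(A_6\oplus\la{210})^+$ has determinant $30$. These members have $C>0$ and no component $A_{5k-1}$. A $5$-root would lie on the line of $\la{210}$, so its type would be divisible by $7$, which is impossible. This contradicts Lemma \ref{proots}.

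\smallskip
\textit{Case 3: $G_5$ is the anisotropic plane.} If $r\geq8$, then $S\oplus K'$ with a root of type $d_0$ gives $\mu_5=\mu_1>0$, while $A_4\oplus K'$ with a root of type $5$ gives $2\mu_5=5\mu_1$. So $r\leq7$.

Suppose that $1/3\in Q(G)$. Then some $K'\in\g-J'$ contains $A_2$; for $r=6$ the signature excludes the exceptions in Lemma \ref{realize} (1). If $|G_3|=9$, we can take this $A_2$ to be a summand, and $2\mu_3=3\mu_1+3\mu_3$ contradicts \eqref{threefive}. If $|G_3|=3$, then $S$ splits off; for $r=6$ the complement is $A_2$ or $D_1\oplus\la6$. So $\mu_5=\mu_1$, and \eqref{threefive} gives $2\mu_1\geq3\mu_1>0$, a contradiction.

Suppose that $G_3=0$. We use
\begin{gather*}
S\oplus D_3,\qquad S\oplus kA_1\sim A_4\oplus\la{10}\oplus(k-1)A_1\quad(k=2,3),\\
A_4\oplus D_1\oplus\la{10}\sim(D_4\oplus\la{20})^+\oplus\la{10}.
\end{gather*}
These represent the four possible genera. They give $\mu_1+2\mu_2=0$ or $\mu_1+\mu_2=0$, which contradicts admissibility.

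Suppose finally that $G_3\simeq G_{E_6}$. Then $J_{15}$ splits off, and $C(J_{15}\oplus K')=2\mu_1>0$, as we see by choosing $K'$ with a root of type $d_0$. So no $K'$ contains $A_2$. Hence $r=6$ and $G_2\simeq G_{D_4}$, that is, $D_4\oplus A_2(5)\in\g$. This proves Proposition \ref{large}.

\section{The primes two and three}\label{sec:small}

\begin{proposition}\label{small}
If no prime $p\geq5$ divides $|G|$, then $2U\oplus K$ appears in the first table of Theorem \ref{maximal}.
\end{proposition}

\begin{proof}
By \S\ref{ssec:genera}, $\g$ is the genus of $(D_k\oplus Z)^+$ for one of the eight lattices $Z$ in that table, and $r\leq24$. For every pair $(Z,k)$ which is not listed there, we exhibit members of $\g$ below. Juxtaposition means orthogonal sum, and $Y$ stands for a complementary summand.
{\small
\[
\begin{array}{l|l|l|l}
Z&k&\text{members}&\text{consequence}\\ \hline
0&19,21,22,23&E_8D_{k-8},\ E_8^2D_{k-16}&16\mu_1=0\\ \hline
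A_1,A_2,A_1A_2&11;\ \geq13,\ \neq16&D_kZ,\ E_8D_{k-8}Z&16\mu_1=0\\
A_1,A_1A_2&14,22&E_8E_7Y&30\mu_1=18\mu_1\\ \hline
A_1A_2&7&E_7A_2D_1,\ E_8\la6D_1,&18\mu_1=30\mu_1=3\mu_1+3\mu_3\\
&&D_7A_1A_2&\quad=12\mu_1+2\mu_2\\
&9,10,12&E_7A_2D_{k-6},\ E_8\la6D_{k-6}&18\mu_1=30\mu_1\\
&16&E_8(D_{10}\la6)^+&30\mu_1=18\mu_1\\ \hline
A_2^2&7&A_2(E_7\la4\la6)^+&3\mu_1+3\mu_3=2\mu_2=2\mu_3\\
&\geq9&E_6^2Y,\ E_8A_2^2Y&12\mu_1=30\mu_1\\ \hline
A_1A_2^2&3,5,7&D_kA_1A_2^2,\ D_{k+2}\la6A_2,&\mu_1=0,\ 2\mu_2=3\mu_3,\\
&&A_5(D_{k-1}\la{12})^+&\mu_2=0\\
&6&A_5E_6,\ E_7A_2^2&\mu_1=\mu_3=0\\
&\geq8&E_6^2Y,\ E_8A_2^2Y&12\mu_1=30\mu_1\\ \hline
A_5&5,6,7&A_5D_k&(2k-8)\mu_1+2\mu_2=0\\
E_6&5,7&E_6D_k,\ E_8(D_{k-3}\la{12})^+&\mu_1=\mu_2=0\\
E_6&6&E_7A_5&18\mu_1=6\mu_1\\
A_5,E_6&\geq8&E_8A_5Y\text{ or }E_8E_6Y&\mu_1=0
\end{array}
\]}%
The third row replaces the second in the cases where $D_kZ$ is not maximal. Each consequence follows from Lemma \ref{coxeter}, using that two members with a common component have the same $C$. In every row either $r\geq12$ and $\mu_1=0$, or $\mu_1=\mu_2=\mu_3=0$. Both are impossible.
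\end{proof}

\section{Construction of the reflective forms}\label{sec:constr}

We recall the quasi-pullback (\cite{BKPS}, \cite{Gr}). Let $F$ be a reflective form on a lattice, and let $M'$ be a primitive sublattice of signature $(n',2)$. Divide $F$ by the equations of its zero mirrors that contain the domain of $M'$, with their multiplicities, and restrict. The result is a nonzero modular form for a finite-index subgroup of $\Or^+(M')$, of weight at least that of $F$. It vanishes only on the traces of the other mirrors. The form $\Phi_{12}$ on $II_{26,2}$ vanishes exactly on the mirrors of the vectors with $Q=1$ \cite{Bo1}.

\begin{lemma}\label{pullback}
Let $K$ be a sublattice of a Niemeier lattice $N$, and let $R=K^\perp$. Suppose that $1-Q(y)$ is the reciprocal of an integer for every $y\in R^\vee$ with $Q(y)<1$. Then a quasi-pullback of $\Phi_{12}$ to $M(K)$ is reflective.
\end{lemma}

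\begin{proof}
The hypothesis passes to $R^+$, whose discriminant form is opposite to that of $M(K)$. So the two glue to $II_{26,2}$. The quasi-pullback vanishes only on divisors $x^\perp$ with $x\in M(K)^\vee$ and $Q(x)=1/m$. These are mirrors, since $mx\in M(K)$ by maximality.
\end{proof}

The hypothesis holds if $R$ is a sum of lattices $D_4$, $D_l$ $(l\geq6)$, $E_6$, $E_7$. Indeed, their nonzero dual vectors have $Q\in\{1/2,2/3,3/4,7/8\}$ or $Q\geq1$. With $N=D_{24}^+$, $D_{16}^+\oplus E_8$ and $3E_8$, this settles all listed cases with $Z=0,A_1,A_2$, and the cases $k=8$ with $Z=A_1\oplus A_2$ and $Z=2A_2$.

For the other cases we refine a criterion of Gritsenko--Nikulin \cite{GN3}. Let $y\in R^\vee$ with $0<Q(y)<1$. Choose $x=x_K+y\in N$ with $x_K$ minimal in its class in $K^\vee/K$. Below we always have $Q(x_K)<2$. If $Q(x_K)\leq1$, then $Q(x)=1$ and $1-Q(y)=Q(x_K)$. Otherwise $Q(x)=2$ and $1-Q(y)=Q(x_K)-1$. So it suffices to inspect the projections of the roots of $N$, and the class minima exceeding $1$.

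In the next table, Niemeier lattices are named by their root systems (\cite{CS} Chapter 16). The summands of $K$ are placed, in order, in distinct components, with $D_k\subset D_l$ the coordinate embedding. The generator $z$ of $\la6$ is a sum of three roots, one from each remaining $A_5$. For $P_i$ we take a glue vector $g$ with $Q(g)=2$ whose part $g'$ in the chosen component $A_5$, $D_6$ or $E_7$ has $Q(g')=3/4$. Then $2(g-g')$ generates $\la{10}$.
{\small
\[
\begin{array}{l|l|l|l}
K&N&\text{projected roots}&\text{minima}>1\\ \hline
D_kA_1A_2,\ D_kA_2^2\ (k\leq6)&D_{10}E_7^2&1/2,\,1/3,\,1/4&13/12,\,7/6,\ *\\
D_4A_1A_2^2&E_6^4&1/2,\,1/3,\,1/4&13/12,\,7/6,\ *\\
D_kA_2\la6\ (k=3,4)&D_4A_5^4&1/2,\,1/3,\,1/12&25/24,\,13/12,\,9/8,\,7/6,\,5/4,\ *\\
D_kA_5\ (k\leq4)&D_4A_5^4&1/2&25/24,\,9/8,\,7/6,\,5/4\\
D_kE_6\ (k\leq4)&D_7E_6A_{11}&1/2&25/24,\,7/6\\
A_4A_2,\ A_4A_1^2&A_4^6&1/3,\,1/4&11/10\\
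A_6&A_6^4&&\\
A_9&A_9^2D_6&&21/20,\,6/5,\,5/4\\
P_6,\ P_7,\ P_8&A_5^4D_4,\ D_6^4,\ E_7^2D_{10}&1/5&
\end{array}
\]}%
The third column lists the values of $Q$ other than $0$ and $1$. All displayed values are of the required form. An asterisk marks further classes, which cannot occur because they force $Q(x)>2$:
\begin{itemize}
\item In the first row, $x$ would have a spinor part in $D_{10}^\vee$ and nonzero parts in both copies of $E_7^\vee$. Then $Q(x)\geq5/4+3/2$.
\item In the second row, $x$ would have four nonzero parts. Then $Q(x)\geq8/3$.
\item In the third row, $x$ would have nonzero parts in the first two components, and $|(x,z)|=3$. Then $Q(x)\geq1/2+5/12+5/4$.
\end{itemize}
Since $D_kA_2\la6\sim D_{k-2}A_1A_2^2$ for $k=3,4$, we have now treated all lattices of Theorem \ref{maximal} but two.

\smallskip
\textit{The lattice $K=A_4\oplus A_3$.} Embed $K$ primitively in three ways, with complements $R_1,R_2,R_3$. The first embedding is in two components of $A_4^6$. The second and third are in the components $A_5,D_4$ and $A_5,A_5$ of $A_5^4D_4$. Each $\theta_{R_i}/\Delta$ is an input for $2U\oplus K$.

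The only class minimum exceeding $1$ is $11/10$. For the other nonzero classes, the polar coefficient counts the roots of $N$ with a given minimal projection. So, apart from $q^{-1}$ and the terms $q^{-1/10}$, the polar terms of the three inputs are
\[
q^{-3/8};\qquad q^{-2/5},\ 2q^{-1/2};\qquad q^{-2/5},\ 2q^{-3/8}.
\]
Hence $(2\theta_{R_1}+\theta_{R_2}-\theta_{R_3})/\Delta$ has only the polar coefficients $c_1=c_2=2$ and $c_{10}$. The first assertion of Lemma \ref{coxeter} uses no positivity. Applied to $(D_6\oplus\la{20})^+\sim K$, it gives $c_{10}=110$. So the lift is holomorphic and reflective.

\smallskip
\textit{The lattice $K=D_4\oplus A_2(5)$.} The lattice $2U\oplus S\oplus S$, of genus $II_{10,2}(5^{+4})$, is reflective by \cite{W1} Theorem 1.1. Its mirrors are orthogonal to lattice vectors with $Q=1$ or to dual vectors with $Q=1/5$. Let $X\simeq A_2(10)$ be the diagonal in $A_2(5)\oplus A_2(5)$. It splits off at $5$, and comparison of discriminant forms gives $X^\perp\simeq2U\oplus K$.

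The values of $Q$ on $X^\vee$ are $t/30$ with $t=0,1,3,4,7,\dots$, and lattice vectors project into $5X^\vee$. So the quasi-pullback to $X^\perp$ vanishes only on divisors $x^\perp$ with $x$ in the dual lattice and $Q(x)\in\{1,1/5,1/6,1/10,1/15\}$. It is therefore reflective.

\begin{proof}[Proof of Theorems \ref{main}--\ref{primes}]
Propositions \ref{reduction}, \ref{large} and \ref{small}, together with these constructions, give the list of $64$ lattices. They also show that every reflective lattice spans a space similar to that of a listed one.

By the Hasse principle for similarity \cite{On}, two spaces of signature $(n,2)$ are similar if and only if they have the same Witt index at every prime and, for even $n$, the same determinant modulo squares. For odd $n$ the odd primes suffice, by the product formula. The Witt indices of the listed spaces with odd $n$ are maximal at all $p\geq5$, and both possible indices at $3$ occur exactly for $n=9,11,13$. For even $n$ the determinant separates the classes, with three exceptions. These are $(Z,n)=(A_1\oplus2A_2,8)$, $(2A_2,10)$ and $(2A_2,14)$, where the anisotropic kernel at $3$ has dimension $4$. This leaves the $36$ entries in boldface, each of which was obtained from Lemma \ref{pullback}.

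Theorem \ref{primes} follows from the last assertion of Proposition \ref{reduction} and the tables of Theorem \ref{maximal}, which also show that every stated case occurs.
\end{proof}

\end{document}
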